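\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ho}{\mathsf{H}_s}
\newcommand{\Pa}{\mathsf{P}_s}
\newcommand{\Co}{\mathsf{C}_s}
\newcommand{\Full}{\mathrm{Full}}
\newcommand{\Part}{\mathrm{Part}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}
\renewcommand{\thepart}{\Roman{part}}

\title[A Traveling Salesman theorem for H\"older curves]{A necessary and sufficient Traveling Salesman theorem for H\"older curves}
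\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the subsets of $(1/s)$-H\"older curves, for every $s\geq1$ and in every Banach space, by a multiscale packing condition. The condition determines the best H\"older constant up to a factor that depends only on $s$. This replaces the sufficient condition of Badger, Naples, and Vellis by one that is also necessary. We also answer their question about the curves themselves: a metric continuum is a $(1/s)$-H\"older image of $[0,1]$ if and only if it carries a finite measure that gives mass at least $r^s$ to the central component of every ball of radius $r$ up to its diameter. It follows that connected attractors of iterated function systems have H\"older parameterizations at the similarity dimension, and that the H\"older dimension of a Peano continuum equals its $S$-dimension.
\end{abstract}

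\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a Banach space and let $s\geq 1$. A \emph{$(1/s)$-H\"older curve} is the image of a map $f:[0,1]\to X$ with $|f(t)-f(t')|\leq H|t-t'|^{1/s}$ for some finite $H$. Which sets lie on such a curve? For $s=1$ the answer is the Analyst's Traveling Salesman theorem of Jones \cite{Jones}, Okikiolu \cite{Ok}, and Schul \cite{Schul}, which holds in Euclidean and Hilbert spaces. It is phrased in terms of the numbers $\beta_E(Q)$, the least possible maximal distance from points of $E\cap Q$ to a line, divided by $\diam Q$.

For $s>1$, Badger, Naples, and Vellis \cite[Theorem 1.1]{BNV} found $\beta_0=\beta_0(N,s)>0$ such that a bounded set $E\subset\R^N$ lies on a $(1/s)$-H\"older curve whenever
\begin{equation}\label{e:BNV}
\sum_{Q\text{ dyadic},\ \beta_E(3Q)\geq\beta_0}(\diam Q)^s<\infty .
\end{equation}
As they point out, this is far from necessary. It fails for the square with $s=2$ and for the Sierpi\'nski carpet with $s=\log_38$. In this paper we give a condition that is necessary and sufficient. It depends only on the metric of $E$.

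\subsection{The H\"older Traveling Salesman theorem}
Throughout, $E\subset X$ is a closed set with at least two points; passing to the closure does not affect the problem. Let $\Ho(E)\in(0,\infty]$ be the infimum of $H^s$ over all maps $f$ as above whose image contains $E$. Balls $B(x,r)$ are closed. A number is \emph{dyadic} if it is an integer power of $2$, and $\D(E)$ is the set of dyadic numbers $\e\leq\diam E$. An \emph{$\e$-chain} is a finite sequence in which consecutive points are at distance less than $\e$.

For $x\in E$ and $\e,r>0$, define the \emph{island}
\[
I_E(x,\e,r):=\{y\in E:\ \text{some $\e$-chain in $E\cap B(x,r)$ joins $x$ to $y$}\}.
\]
We call $x$ its center, $\e$ its level, and $r$ its radius, and regard them as part of the island. A H\"older curve that visits the center and wants to get away has two options. It can jump a distance at least $\e$ to another part of $E$, which takes time $\e^s$. Or it can travel a distance $r$ along the island, which takes time $r^s$. The following dual definitions account for these costs.

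\begin{definition}[packings]\label{d:pack}
A \emph{packing} of $E$ is a finite family of islands $I_i=I_E(x_i,\e_i,r_i)$ with $\e_i\in\D(E)$ such that
\begin{enumerate}
\item[(P1)] islands of the same level are pairwise disjoint, and
\item[(P2)] $\sum_i(\e_i/r_i)^s\,\mathbf 1_{I_i}(y)\leq1$ for all $y\in E$.
\end{enumerate}
Let $\Pa(E)$ be the supremum of $\sum_i\e_i^s$ over all packings.
\end{definition}

\begin{definition}[covers]\label{d:cover}
A \emph{cover} of $E$ consists of a finite Borel measure $\mu$ on $E$ and finite sets $Z_\e\subset E$, $\e\in\D(E)$, such that for all $x\in E$, $\e\in\D(E)$, and $r\geq\e$,
\begin{equation}\label{e:cover}
I_E(x,\e,r)\cap Z_\e\neq\emptyset\qquad\text{or}\qquad\mu(I_E(x,\e,r))\geq r^s.
\end{equation}
Its \emph{cost} is $\mu(E)+\sum_{\e\in\D(E)}\e^s\card Z_\e$. Let $\Co(E)$ be the infimum of the costs of covers.
\end{definition}

\begin{thm}[H\"older Traveling Salesman]\label{t:main}
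Let $s\geq1$ and let $E$ be a closed subset of a Banach space, with at least two points. The following are equivalent.
\begin{enumerate}
\item $E$ is contained in a $(1/s)$-H\"older curve.
\item $E$ has a cover of finite cost.
\item $\Pa(E)<\infty$.
\end{enumerate}
More precisely,
\[
\Pa(E)\leq\Co(E)\leq5\,\Ho(E)\leq C(s)\,\Pa(E),
\]
where $C(s)$ depends only on $s$.
\end{thm}

No flatness, doubling, or connectedness is assumed. A cover certifies that a curve exists, a sequence of packings certifies that none does, and one of the two certificates is always available. The proof also gives an explicit stopping time sum comparable to $\Ho(E)$; see Remark \ref{r:explicit}.

Unlike Jones' sum, our quantities are not sums of local terms, and they can behave quite differently. In \S\ref{s:example} we compute them for products of a Cantor set and an interval. For these sets \eqref{e:BNV} requires a certain sequence to lie in $\ell^1$, whereas the exact condition is that it lie in $\ell^{s/(s-1)}$.

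\subsection{Overview of the proof of Theorem \ref{t:main}}
The first two inequalities are elementary (\S\ref{s:prelim}). The third has three steps.

In \S\ref{s:mass} we go from small levels to large ones and add mass to islands that have too little. This produces a cover down to any given scale. A constant proportion of its cost is carried by a packing, so the cost is controlled by $\Pa(E)$.

In \S\ref{s:tree} we turn a cover of a finite set into a weighted spanning tree. The tree has the property that an arc whose ends are at distance $\rho$ carries, together with everything that hangs from it, weight at least $\rho^s$.

In \S\ref{s:tour} we parameterize such a tree. A depth-first tour need not work, because it can descend a long way while all of the available weight hangs on its other side. We traverse each edge up to six times instead, and slow each traversal down by detours of limited size into the side branches.

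\subsection{Wa\.zewski type theorem for all continua}
A \emph{continuum} is a compact connected metric space with at least two points. Wa\.zewski's theorem says that a continuum is a Lipschitz image of $[0,1]$ exactly when it has finite length. For $s>1$, even an Ahlfors $s$-regular curve need not be a $(1/s)$-H\"older curve \cite[\S9.2]{BNV}, and \cite[\S1.3]{BNV} asks for a metric, geometric, or topological characterization. Let $K(x,r)$ denote the connected component of $x$ in the ball $B(x,r)$ of a continuum $\Gamma$.

\begin{thm}[H\"older Wa\.zewski]\label{t:waz}
Let $s\geq1$ and let $\Gamma$ be a continuum. The following are equivalent.
\begin{enumerate}
\item There is a $(1/s)$-H\"older surjection $f:[0,1]\to\Gamma$.
\item There is a finite Borel measure $\mu$ on $\Gamma$ with $\mu(K(x,r))\geq r^s$ for all $x\in\Gamma$ and $0<r\leq\diam\Gamma$.
\item The supremum $\Pi_s(\Gamma)$ of $\sum_ir_i^s$, over finite families of pairwise disjoint sets $K(x_i,r_i)$ with $0<r_i\leq\diam\Gamma$, is finite.
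\end{enumerate}
The infimum of $H^s$ in {\rm(1)}, the infimum of $\mu(\Gamma)$ in {\rm(2)}, and $\Pi_s(\Gamma)$ are comparable, with constants depending only on $s$.
\end{thm}

We record three consequences. A continuum has \emph{bounded turning} if, for some constant $L$, any two points $x,y$ lie in a connected subset of diameter at most $L\,d(x,y)$. An \emph{iterated function system} is a finite family of contractions $\phi_i$ of a complete metric space. Its \emph{attractor} is the unique nonempty compact set with $\Gamma=\bigcup_i\phi_i(\Gamma)$, and its \emph{similarity dimension} is the solution $s$ of $\sum_i(\operatorname{Lip}\phi_i)^s=1$. Finally, $S_\Gamma(\e)$ is the least number of connected sets of diameter at most $\e$ that cover $\Gamma$.

\begin{cor}\label{c:all} Let $\Gamma$ be a continuum.
\begin{enumerate}
\item If $\Gamma$ has bounded turning and is Ahlfors $s$-regular, then $\Gamma$ is a $(1/s)$-H\"older image of $[0,1]$.
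\item If $\Gamma$ is the attractor of an iterated function system of similarity dimension $s$, then $\Gamma$ is a $(1/s)$-H\"older image of $[0,1]$.
\item If $\Gamma$ is locally connected, then
\[
\inf\{s:\Gamma\text{ is a $(1/s)$-H\"older image of }[0,1]\}=\limsup_{\e\downarrow0}\frac{\log S_\Gamma(\e)}{\log(1/\e)}.
\]
\end{enumerate}
\end{cor}

Badger and Vellis \cite{BV2} proved (2) for all exponents $1/\alpha$ with $\alpha>s$ and left the endpoint as an open problem. The endpoint was known for self-similar sets of positive $\mathcal H^s$ measure \cite{Remes,BV2} and for systems without branching \cite{BV2}. The two sides of (3) are the H\"older dimension and the $S$-dimension of $\Gamma$. Their equality is a question of Banakh and Tuncali \cite[Problem 4.5]{BT}, and it was proved up to a factor of $2$ in \cite{BMNS}.

\subsection{Related work}
Convergence of $\sum_kN(E,2^{-k})2^{-ks}$, where $N$ denotes covering numbers, is sufficient for $E$ to lie on a $(1/s)$-H\"older curve. This is due to Badger and Vellis \cite{BV1} in $\R^N$ and to Balogh and Z\"ust \cite{BZ} in complete quasiconvex spaces. It corresponds to covers with $\mu=0$. Badger and McCurdy \cite{BM} extended the construction of \cite{BNV} to Banach spaces. Obstructions for products of Cantor sets go back to Mart\'in and Mattila \cite{MM}. Proposition 1.3 of \cite{BNV} is a Wa\.zewski type theorem for flat, lower regular continua. It gives injective parameterizations, which we do not.

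The closest earlier result is that of Balka and Keleti \cite{BK}. They show that a compact metric space $E$ is a $(1/s)$-H\"older image of a compact subset of $\R$ if and only if $\delta^s(E)<\infty$. Here $\delta^s(E)$ is the supremum, over finite subsets of $E$, of the least $s$-variation of an ordering of the subset. This reduces the problem to finding good tours of finite sets. Theorem \ref{t:main} solves that problem up to a constant, in terms that involve no orderings; see Remark \ref{r:metric}.

We use several ideas from elsewhere. Spending time in side branches to slow down a tour is the basis of Remes' method \cite{Remes}. Island packings are analogous to the dual solutions in primal-dual network design \cite{GW}. Lemma \ref{l:decomp} is a finite form of an argument of Papasoglu \cite{Pap}. Using a layered decomposition to make connected clusters disjoint, as in Lemma \ref{l:partition}, appears in \cite{DEL}. Lemma \ref{l:color} is due to Asinowski et al.\ \cite{Asi}. We include proofs of these three lemmas in the appendices.

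\part{Proof of the H\"older Traveling Salesman Theorem}

\section{Preliminaries}\label{s:prelim}

We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on $s$, and $a\simeq b$ if also $b\lesssim a$. We often use that the sum of $\e^s$ over dyadic $\e\leq t$ is at most $2t^s$.

\subsection{Islands}
An island is relatively open in $E\cap B(x,r)$, so it is a Borel set. It grows with $\e$ and with $r$. We omit the subscript $E$ when the set is clear.

\begin{lem}\label{l:basic}
\begin{enumerate}
\item If $\e'\leq\e$, $r'\leq r$, and $I(x',\e',r')$ meets $I(x,\e,r)$, then $x'\in I(x,\e,3r)$.
\item If $\Pa(E)<\infty$, then $E$ is compact.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), concatenate the chains from $x$ and from $x'$ to a common point. The result stays in $B(x,r+2r')$.

For (2), let $\e\in\D(E)$ and take finitely many points $x_i\in E$ at mutual distances at least $\e$. The islands $I(x_i,\e/4,\e/4)$ form a packing, so there are at most $4^s\e^{-s}\Pa(E)$ such points. Hence $\D(E)$ is bounded above and $E$ is totally bounded. It is also complete.
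\end{proof}

\subsection{The necessary half}

\begin{prop}\label{p:nec}
$\Pa(E)\leq\Co(E)\leq5\Ho(E)$.
\end{prop}

\begin{proof}
Take a packing and a cover. By (P2), $r_i\geq\e_i$ for each $i$. By (P1), at most $\card Z_\e$ islands of level $\e$ meet $Z_\e$. Each remaining island satisfies $\e_i^s\leq(\e_i/r_i)^s\mu(I_i)$, and by (P2) these terms add up to at most $\mu(E)$. This proves the first inequality.

For the second, rescale time so that $f:[0,L]\to X$ satisfies $|f(t)-f(t')|^s\leq|t-t'|$ and its image contains $E$. We must find a cover of cost at most $5L$. Let $A=f^{-1}(E)$, a compact set. Call the bounded components $(a,b)$ of $\R\setminus A$ \emph{gaps}. Let $\mu$ be the image under $f$ of Lebesgue measure on $A$, plus a mass $b-a$ at $f(a)$ for each gap. Put
\[
Z_\e=\{f(\max A)\}\cup\{f(a):(a,b)\text{ is a gap and }|f(a)-f(b)|\geq\e\}.
\]
These sets are finite, and the cost is at most $L+2(\diam E)^s+2\sum_{\text{gaps}}(b-a)\leq5L$.

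Suppose that $I=I(x,\e,r)$ misses $Z_\e$, and let $f(t_0)=x$. Since $f(\max A)\notin I$, we may define $t_1=\inf\{t\in A:t>t_0,\ f(t)\notin I\}$. We claim that $|f(t_1)-x|\geq r$. Assume otherwise. If $t_1>t_0$ is the right end of a gap $(a,t_1)$, then $f(a)\in I$, so $|f(a)-f(t_1)|<\e$ and $f(t_1)\in I$. If not, then $t_1=t_0$ or $t_1$ is a limit of points of $A\cap[t_0,t_1)$, and again $f(t_1)\in I$. By continuity, $f(t)\in I$ for all $t\in A$ near $t_1$. This contradicts the definition of $t_1$ and proves the claim.

Each point of $[t_0,t_1)$ either lies in $A$ and is mapped into $I$, or lies in a gap whose left end is mapped into $I$. Therefore $\mu(I)\geq t_1-t_0\geq r^s$.
\end{proof}

\subsection{Weighted trees}
Let $\T$ be a tree whose vertex set is a finite subset of $X$. We regard $\T$ as a one-dimensional complex in which each edge $e$ is a copy of the segment between its endpoints, of length $|e|$. The natural map $\T\to X$ need not be injective. For $x,y\in\T$ we write $|x-y|$ for the distance between their images. For $x\neq y$, let $\T(x,y)$ be the component of $\T\setminus\{x,y\}$ that contains the open arc between $x$ and $y$.

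\begin{definition}
An \emph{admissible weight} on $\T$ is a finite measure $w$ without atoms that has constant density on each edge and satisfies
\begin{equation}\label{e:adm}
w(\T(x,y))\geq|x-y|^s\qquad\text{for all distinct }x,y\in\T.
\end{equation}
\end{definition}

\section{Distribution of mass}\label{s:mass}

Assume that $\Pa(E)<\infty$ and fix $\delta\in\D(E)$. We treat the finitely many levels $\e\in\D(E)$ with $\e\geq\delta$ in increasing order. At each level we select some islands, let $Z_\e$ be the set of their centers, and place mass $\e^s$ at each point of $Z_\e$. Let $\mu_{<\e}$ be the measure formed by the masses placed at earlier levels.

The selection at level $\e$ goes as follows. For dyadic $r\geq4\e$, call $I(x,\e,r)$ \emph{light} if
\[
\mu_{<\e}(I(x,\e,3r))<r^s.
\]
For $r=4\e,8\e,\dots$ in turn, keep selecting light islands of radius $r$ that are disjoint from all islands already selected at level $\e$, for as long as this is possible. The selected centers are at mutual distances at least $\e$, so by compactness there are finitely many. Let $\mu$ be the final measure and put
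\[
\Sigma_\delta(E):=\mu(E)=\sum_{\e\geq\delta}\e^s\card Z_\e.
\]

\begin{lem}\label{l:greedy}
Let $x\in E$, let $\e\in\D(E)$ with $\e\geq\delta$, and let $r\geq12\e$. Then $I(x,\e,r)$ meets $Z_\e$ or has $\mu$-measure at least $(r/6)^s$. Moreover, $x$ is within $8\delta$ of $Z_\delta$.
\end{lem}

\begin{proof}
Choose a dyadic $r'$ with $3r'\leq r<6r'$. Then $r'\geq4\e$. If $I(x,\e,r')$ is not light, the second alternative holds. If it is light, it meets a selected island of level $\e$ and radius at most $r'$, and Lemma \ref{l:basic}(1) gives the first alternative. At level $\delta$ all islands are light, so $I(x,\delta,4\delta)$ meets a selected island of radius $4\delta$.
\end{proof}

\begin{prop}\label{p:prune}
$\Sigma_\delta(E)\leq5\Pa(E)$.
\end{prop}

\begin{proof}
For a selected island $I$, write $x_I,\e_I,r_I$ for its center, level, and radius. Put $3I=I(x_I,\e_I,3r_I)$ and $\theta_I=(\e_I/r_I)^s\leq1/4$. We go through the levels in \emph{decreasing} order. We discard $I$ if there is a point $y\in I$ with
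\begin{equation}\label{e:discard}
\sum\{\theta_J:\ J\text{ kept},\ \e_J>\e_I,\ r_J\geq r_I,\ y\in J\}>1/4,
\end{equation}
and we keep $I$ otherwise.

Every $J$ in \eqref{e:discard} has $x_I\in3J$, by Lemma \ref{l:basic}(1). Since the islands $J$ are light,
\[
\sum_{I\text{ discarded}}\e_I^s\leq4\sum_{J\text{ kept}}\theta_J\sum_{\substack{I:\ \e_I<\e_J\\ x_I\in3J}}\e_I^s
=4\sum_{J\text{ kept}}\theta_J\,\mu_{<\e_J}(3J)\leq4\sum_{J\text{ kept}}\e_J^s.
\]

It remains to show that the kept islands form a packing. Condition (P1) holds by construction. Fix $y\in E$. The kept islands that contain $y$ have distinct levels, and we list them as $I_1,\dots,I_n$ in order of decreasing level. Call $i$ a \emph{record} if the radius of $I_i$ is smaller than the radii of all earlier islands in the list. The island of the last record was kept, so the values $\theta$ at the other records add up to at most $1/4$. Hence the values at all records add up to at most $1/2$. For any $i$, let $l\leq i$ be the most recent record. Then $r_{I_i}\geq r_{I_l}$ and $\e_{I_i}\leq2^{l-i}\e_{I_l}$, so $\theta_{I_i}\leq2^{l-i}\theta_{I_l}$. Therefore $\sum_i\theta_{I_i}\leq1$, which is (P2).
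\end{proof}

\section{Spanning tree algorithm}\label{s:tree}

The goal of this section is the following statement.

\begin{prop}\label{p:tree}
Let $V\subset X$ be a finite set with at least two points. Let $\mu$ be a finite measure on $V$ and let $Z_\e\subset V$ for $\e\in\D(V)$. Suppose that the islands of $V$ satisfy \eqref{e:cover} whenever $r\geq16\e$, and put $W=\mu(V)+\sum_\e\e^s\card Z_\e$. Then there is a tree $\T$ with vertex set $V$ and an admissible weight $w$ with $w(\T)\lesssim W$. If $\card Z_\eta=1$ for some $\eta\in\D(V)$, then all edges of $\T$ are shorter than $\eta$.
\end{prop}

We build $\T$ by repeatedly merging cells, using the next lemma, which is proved in Appendix \ref{a:partition}. The diameter of a family of sets means the diameter of its union.

\begin{lem}\label{l:partition}
There is a dyadic $\lambda=\lambda(s)\geq32$ with the following property. Let $\Q$ be a finite family of disjoint nonempty subsets of $X$, called cells, and let $\mathcal G$ be a graph with vertex set $\Q$. Suppose that certain subfamilies of $\Q$ are called heavy. Assume that, for some $r>0$:
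\begin{enumerate}
\item a family that contains a heavy family or has at least $\lambda^s$ members is heavy;
\item any two adjacent cells form a family of diameter at most $4r$;
\item every cell belongs to a connected heavy family of diameter at most $4r$.
\end{enumerate}
Then $\Q$ can be partitioned into connected heavy families of diameter at most $\lambda r$.
\end{lem}

\subsection{Step 0}
Put $M=\lambda^s$ and $\Lambda=(2^{10}\lambda)^s$. Let $G_0$ be a minimum spanning tree of $V$. Letting $r\to\infty$ in \eqref{e:cover}, we see that every $\e$-chain component of $V$ meets $Z_\e$. The number of edges of a minimum spanning tree of length at least $\e$ is one less than the number of these components. Thus
\begin{equation}\label{e:mst}
\card\{e\in G_0:|e|\geq\e\}\leq\card Z_\e-1\quad(\e\in\D(V)),\qquad\sum_{e\in G_0}|e|^s\leq2^sW.
\end{equation}

Form a measure $\nu$ from $\mu$ as follows. Add mass $\e^s$ at each point of each $Z_\e$, add mass $|e|^s$ at both ends of each edge $e$ of $G_0$, and multiply the result by $\Lambda$. Then $\nu(V)\lesssim W$, and every point has positive mass.

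For dyadic $\e$, let $G_\e$ consist of $G_0$ and all pairs of points at distance less than $\e$. For $\e$ dyadic or zero, let $d_\e(x,y)$ be the least diameter of a path in $G_\e$ from $x$ to $y$. This is a metric on $V$ with $d_\e(x,y)\geq|x-y|$. Its closed balls $B_\e(x,r)$ are connected in $G_\e$ and grow with $\e$, and they equal $B_0(x,r)$ for small $\e$. For $\e>0$ we have $I_V(x,\e,r)\subset B_\e(x,2r)$.

Choose a dyadic $r_0$ smaller than all distances between distinct points of $V$, with $r_0^s\leq\nu(\{v\})$ for all $v$. Put $r_k=\lambda^kr_0$, and let $n$ be the least integer with $r_n\geq\diam V$. We construct increasingly coarse partitions $\Q_0,\dots,\Q_n$ of $V$ and increasing forests $F_0\subset\dots\subset F_n$ such that the components of $F_k$ are the cells of $\Q_k$, and
\begin{equation}\label{e:cells}
\diam Q\leq r_k\quad\text{and}\quad\nu(Q)\geq r_k^s\qquad\text{for all }Q\in\Q_k.
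\end{equation}
The partition $\Q_0$ consists of singletons.

\subsection{Step $k+1$}
Suppose that $\Q_k$ and $F_k$ are given, where $k<n$, and write $r=r_k<\diam V$. Call a subfamily of $\Q_k$ \emph{heavy} if its union has $\nu$-measure at least $(\lambda r)^s$. By \eqref{e:cells}, every family of at least $M$ cells is heavy. Choose a point $x_Q$ in each cell $Q\in\Q_k$, and let $N_\e(Q)$ be the family of cells that meet $B_\e(x_Q,r)$. For dyadic $\e\leq2^{-10}r$, call $Q$ \emph{$\e$-bad} if $N_\e(Q)$ is not heavy.

\begin{lem}\label{l:bad}
If $Q$ is $\e$-bad, then every $y\in B_\e(x_Q,r/2)$ satisfies $d_\e(y,Z_\e)\leq r/32$. Moreover, $\e<2^{-10}r$.
\end{lem}

\begin{proof}
We have $I_V(y,\e,r/64)\subset B_\e(y,r/32)\subset B_\e(x_Q,r)$. So this island has $\mu$-measure less than $(\lambda r)^s/\Lambda<(r/64)^s$. Since $r/64\geq16\e$, it contains a point $z\in Z_\e$. Finally, $\Lambda\e^s\leq\nu(\{z\})<(\lambda r)^s$.
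\end{proof}

Let $\e(Q)$ be the least $\e$, dyadic or zero, for which $N_\e(Q)$ is heavy. By Lemma \ref{l:bad}, it exists and is at most $2^{-10}r$. If $\e(Q)>0$, then $Q$ is $(\e(Q)/2)$-bad.

The cells of $N_{\e(Q)}(Q)$ are connected to each other by edges of $G_{\e(Q)}$. Start from $Q$ and add these cells one at a time, each joined to an earlier cell by such an edge, until the family is heavy. This uses at most $M$ edges, which we call the \emph{links} of $Q$. The resulting family lies in $B(x_Q,2r)$.

Let $\mathcal G$ be the graph on $\Q_k$ in which two cells are adjacent if some link joins them. Lemma \ref{l:partition} applies. The unions of the families that it provides form a partition $\Q_{k+1}$ satisfying \eqref{e:cells}. We obtain $F_{k+1}$ by adding links to $F_k$ so that each new cell is spanned by a tree.

After the last step, we complete $F_n$ to a spanning tree $\T$ by adding edges of $G_0$.

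\subsection{Total cost of the edges}

\begin{lem}\label{l:count}
For $\e\in\D(V)$, there are at most $M(\card Z_\e-1)$ pairs $(k,Q)$ such that $0\leq k<n$ and $Q\in\Q_k$ is $\e$-bad.
\end{lem}

\begin{proof}
Choose nonempty sets $Y_n\subset Y_{n-1}\subset\dots\subset Y_{-1}\subset Z_\e$, where $Y_k$ is a maximal subset of $Z_\e$ whose points have mutual $d_\e$-distances greater than $r_k$. Let $Q\in\Q_k$ be $\e$-bad, and write $x=x_Q$ and $r=r_k$.

Since $\diam V>r$, there is a path in $G_\e$ from $x$ that leaves $B_\e(x,r/8)$. Let $y$ be its first vertex outside this ball, and let $u$ be the preceding vertex. If $|u-y|\geq r/8$, then $uy$ is an edge of $G_0$, and so $\nu(\{u\})\geq\Lambda(r/8)^s\geq(\lambda r)^s$. This is impossible, because $Q$ is $\e$-bad. Hence $r/8<d_\e(x,y)\leq r/4$.

By Lemma \ref{l:bad} and the maximality of $Y_{k-1}$, each of $x$ and $y$ is within $d_\e$-distance $r/32+r/\lambda\leq r/16$ of a point of $Y_{k-1}$. These two points are distinct and lie in $B_\e(x,r/2)$. So at least one of them is not in $Y_k$, and we assign it to $(k,Q)$.

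The sets $Y_{k-1}\setminus Y_k$ are pairwise disjoint and have at most $\card Z_\e-1$ points in total. If $(k,Q)$ and $(k,Q')$ are assigned the same point, then $d_\e(x_Q,x_{Q'})\leq r$, so $Q'\in N_\e(Q)$. This family is not heavy, so it has fewer than $M$ members.
\end{proof}

An edge of $\T$ that is not in $G_0$ is a link of some cell $Q$ and is shorter than $\e(Q)$. By \eqref{e:mst} and Lemma \ref{l:count},
\begin{equation}\label{e:edges}
\sum_{e\in\T}|e|^s\leq2^sW+\sum_{\e\in\D(V)}M(2\e)^s\cdot M\card Z_\e\lesssim W.
\end{equation}
If $\card Z_\eta=1$, then the edges of $G_0$ are shorter than $\eta$ and no cell is $\eta$-bad. Hence $\e(Q)\leq\eta$ for every cell, and all edges of $\T$ are shorter than $\eta$.

\subsection{Proof of Proposition \ref{p:tree}}
It remains to define the weight. Give each edge $e$ the mass $|e|^s$, and let each vertex $v$ hand its mass $\nu(\{v\})$ to one of its edges. Spread the mass of each edge uniformly, and call the resulting measure $w_0$. Then $w_0(\T)\lesssim W$ by \eqref{e:edges}. We show that $w=(8\lambda)^sw_0$ is admissible.

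Let $x,y\in\T$ with $\rho=|x-y|>0$. The vertices cut the arc from $x$ to $y$ into segments. A segment of length $\ell$ inside an edge $e$ has mass at least $\ell|e|^{s-1}\geq\ell^s$. So we are done if some segment has length at least $\rho/8$.

Otherwise the arc contains a whole edge, and $r_0<\rho/8<r_n$. Choose $k$ with $r_k\leq\rho/8<r_{k+1}$. Each cell of $\Q_k$ spans a subtree, so its vertices on the arc are consecutive. If the vertices on the arc belonged to at most two cells, we would have $\rho\leq3\rho/8+2r_k<\rho$. Hence some cell $Q\in\Q_k$ contains a vertex of the arc, but neither the first nor the last one. Every open edge with an endpoint in $Q$ then lies in $\T(x,y)$. Thus $w_0(\T(x,y))\geq\nu(Q)\geq r_k^s\geq(\rho/8\lambda)^s$. \qed

\section{H\"older parameterization}\label{s:tour}

\begin{prop}\label{p:tour}
If $\T$ has an admissible weight $w$, then the image of $\T$ in $X$ is the image of a map $f:[0,1]\to X$ with
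\[
|f(t)-f(t')|^s\lesssim w(\T)\,|t-t'|\qquad\text{for all }t,t'\in[0,1].
\]
\end{prop}

We will share side branches among six traversals by means of the following lemma, which is proved in Appendix \ref{a:color}.

\begin{lem}\label{l:color}
Given real numbers $g_1,\dots,g_n$, one can color the indices with six colors so that, for every $u\in\R$, any $16$ consecutive elements of $\{i:g_i\geq u\}$ include all six colors.
\end{lem}

\subsection{Branches and walks}
We define a finite hierarchy of rooted subtrees, called \emph{branches}. The first is $\T$ itself, rooted at any vertex. Let $\tau$ be a branch with root $o$. Its \emph{height} is $h(\tau)=\max_{z\in\tau}|z-o|$. Its \emph{spine} is an arc from $o$ to a vertex where this maximum is attained. Deleting the open edges of the spine leaves one component at each vertex $v$ of the spine. The components that contain an edge are the \emph{children} of $\tau$, and the child at $v$ has root $v$.

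By induction, every edge of $\T$ at a vertex of $\tau$ other than $o$ belongs to $\tau$. Hence, for $x,y$ on the spine, $\T(x,y)$ is the union of the open arc between $x$ and $y$ and the children rooted on that open arc.

For $z$ on the spine, let $R(z)$ be the maximum of $|z'-o|$ over the points $z'$ of the spine between $o$ and $z$. A child $\tau'$ with root $v$ has \emph{allowance} $a(\tau')=R(v)/2$. It is \emph{short} if $h(\tau')\leq a(\tau')$ and \emph{long} otherwise. We declare $\T$ to be short.

Each branch $\tau$ will have a walk $\Full(\tau)$, and each long branch will also have a walk $\Part(\tau)$. Both start and end at the root. The \emph{detour} of $\tau$ is $\Full(\tau)$ if $\tau$ is short and $\Part(\tau)$ if $\tau$ is long. We denote its duration by $g(\tau)$.

Suppose that the walks of the children of $\tau$ have been defined. List the children in their order along the spine, and color them $1,\dots,6$ by applying Lemma \ref{l:color} to the numbers $g(\tau')$.
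\begin{itemize}
\item $\Full(\tau)$ consists of passes $1,2,3,4$, which run along the whole spine: out, back, out, and back.
\item If $\tau$ is long, $\Part(\tau)$ consists of passes $5$ and $6$. Pass $5$ runs out along the spine to the first point at distance $a(\tau)$ from $o$, and pass $6$ returns.
\item A pass crosses each subarc of an edge in time equal to its $w$-measure. When pass $j$ visits the root of a child of color $j$, it stops and performs the detour of that child.
\item In addition, pass $2$ performs the detours not covered by the previous rule, and it performs $\Full(\tau')$ for every long child $\tau'$.
\end{itemize}

\begin{lem}\label{l:walks}
\begin{enumerate}
\item The walks of $\tau$ together cross each non-vertex point of $\tau$ at least once and at most six times. In particular, $w(\tau)\leq g(\tau)\leq6w(\tau)$ if $\tau$ is short.
\item The detour of a branch $\tau\neq\T$ stays within distance $2a(\tau)$ of its root.
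\end{enumerate}
\end{lem}

\begin{proof}
Both claims follow by induction, starting from branches without children. For (1), note that each walk of each child is performed exactly once. Claim (2) is clear for short branches. If $\tau$ is long, passes $5$ and $6$ visit only spine points with $R(z)\leq a(\tau)$. The detours that they perform therefore have allowance at most $a(\tau)/2$ and stay within $a(\tau)$ of their own roots.
\end{proof}

\subsection{Every pass is slow}
Put $K=\lceil8^s\rceil$ and $c=\frac1{16}(32K+32)^{-s}$.

\begin{lem}\label{l:slow}
Suppose that a pass of $\tau$ crosses the open arc between two points $x,y$ of the spine. Then the crossing takes time at least $c|x-y|^s$, including the walks performed at points of the open arc.
\end{lem}

\begin{proof}
By induction, assume the lemma for the children of $\tau$. Applying it to pass $5$ of a long child $\tau'$ gives $g(\tau')\geq c\,a(\tau')^s$.

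Let $\rho=|x-y|>0$, where $x$ comes before $y$ on the spine. Choose $z$ between them with $|z-x|=\rho/2$. Then $|z-y|\geq\rho/2$ and $R(z)\geq\max\{|x-o|,|z-o|\}\geq\rho/4$. Consider the children rooted strictly between $z$ and $y$. They have allowance at least $\rho/8$, so the long ones have $g\geq c(\rho/8)^s$. Let $N(u)$ be the number of these children with $g\geq u$. By Lemma \ref{l:color}, our pass performs the detours of at least $\lfloor N(u)/16\rfloor$ of those with $g\geq u$.

\emph{Case 1.} At least $16K$ of these children are long. Then the pass performs $K$ detours of duration at least $c(\rho/8)^s$ each, which takes time at least $c\rho^s$.

\emph{Case 2.} Fewer than $16K$ are long. Mark the long ones, and also the $16$ with the largest values of $g$ (or all of them, if there are fewer than $16$). The detours performed by our pass take time at least
\[
\int_0^\infty\Big\lfloor\frac{N(u)}{16}\Big\rfloor du\geq\frac1{16}\int_0^\infty(N(u)-16)_+\,du
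\geq\frac1{16}\sum_{\tau'\text{ unmarked}}g(\tau')\geq\frac1{16}\sum_{\tau'\text{ unmarked}}w(\tau').
\]
The last inequality holds because unmarked children are short. The roots of the marked children cut the arc from $z$ to $y$ into at most $16K+16$ subarcs. One of them has endpoints $x',y'$ with $|x'-y'|\geq\rho/(32K+32)$. The set $\T(x',y')$ consists of this open subarc and unmarked children. Adding the time spent on the spine itself, we find that the crossing takes time at least $\frac1{16}w(\T(x',y'))$. By \eqref{e:adm}, this is at least $c\rho^s$.
\end{proof}

\subsection{Proof of Proposition \ref{p:tour}}
Let $f:[0,L]\to X$ be the image of the walk $\Full(\T)$. By Lemma \ref{l:walks}, $L\leq6w(\T)$ and $f$ covers the image of $\T$.

Suppose that one of the walks of a branch $\tau$ with root $o$ occupies the time interval $[t_0,t_1]$. We claim that
\begin{equation}\label{e:ends}
c\,|f(t)-o|^s\leq2^s\min\{t-t_0,\,t_1-t\}\qquad\text{for all }t\in[t_0,t_1].
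\end{equation}
If $t$ falls in pass $2$ or $3$, then $|f(t)-o|\leq h(\tau)$, while passes $1$ and $4$ each last at least $c\,h(\tau)^s$ by Lemma \ref{l:slow}. Otherwise $t$ falls in the first or last pass of the walk. At time $t$ we are then at a spine point $z$ or on a detour rooted at $z$. By Lemma \ref{l:walks}(2), $|f(t)-o|\leq2R(z)$. Choose $z'$ between $o$ and $z$ with $|z'-o|=R(z)$. The first pass crosses the open arc between $o$ and $z'$ before time $t$, and the last pass crosses it after time $t$. Each crossing lasts at least $cR(z)^s$. This proves \eqref{e:ends}.

Now let $t<t'$, and consider the innermost walk whose time interval contains both times. Say that it is a walk of $\tau$. If $t$ is interior to a walk of a child of $\tau$, let $u$ be the time when that walk ends; otherwise put $u=t$. If $t'$ is interior to a walk of a child, let $u'$ be the time when that walk starts; otherwise put $u'=t'$. Then $t\leq u\leq u'\leq t'$.

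Put $\Delta=((t'-t)/c)^{1/s}$. By \eqref{e:ends}, $|f(t)-f(u)|$ and $|f(u')-f(t')|$ are at most $2\Delta$. Between $u$ and $u'$, at most four passes cross subarcs of the spine of $\tau$, so $|f(u)-f(u')|\leq4\Delta$ by Lemma \ref{l:slow}. Hence $|f(t)-f(t')|\leq8\Delta$. Rescaling $[0,L]$ to $[0,1]$ completes the proof. \qed

\subsection{Proof of Theorem \ref{t:main}}
By Proposition \ref{p:nec}, it remains to prove $\Ho(E)\lesssim\Pa(E)$. We may assume that $\Pa(E)<\infty$, so that $E$ is compact. Let $\delta$ be a small dyadic number, and take $\mu$ and $Z_\e$ from \S\ref{s:mass}.

Let $V$ be a maximal subset of $E$ whose points have mutual distances greater than $16\delta$. It has at least two points when $\delta$ is small, and $\card V\leq\card Z_\delta$ by Lemma \ref{l:greedy}. Choose $p:E\to V$ with $|p(y)-y|\leq16\delta$ for all $y$; it fixes the points of $V$. Let $\mu'$ be $12^s$ times the image under $p$ of the finitely supported measure $\mu$. For $\e\in\D(V)$, put
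\[
Z'_\e=p(Z_{\e/2})\quad\text{if }\e\geq64\delta,\qquad Z'_\e=V\quad\text{if }\e<64\delta.
\]
If $x\in V$, $\e\geq64\delta$, and $r\geq16\e$, then $p$ maps $I_E(x,\e/2,r/2)$ into $I_V(x,\e,r)$. By Lemma \ref{l:greedy}, the latter island meets $Z'_\e$ or has $\mu'$-measure at least $r^s$. For smaller $\e$, every island meets $Z'_\e$. So Proposition \ref{p:tree} applies, with
\[
W\leq(12^s+2^s)\Sigma_\delta(E)+2(32\delta)^s\card Z_\delta\lesssim\Sigma_\delta(E).
\]

Propositions \ref{p:tree} and \ref{p:tour} give a map $f_\delta$ on $[0,1]$ whose image contains $V$, with
\[
|f_\delta(t)-f_\delta(t')|^s\lesssim\Sigma_\delta(E)|t-t'|.
\]
By Proposition \ref{p:prune}, these maps are equicontinuous. They take values in the closed convex hull of $E$, which is compact. By the Arzel\`a--Ascoli theorem, every sequence of them with $\delta\to0$ has a uniformly convergent subsequence, and the image of the limit contains $E$. Therefore
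\begin{equation}\label{e:final}
\Ho(E)\lesssim\liminf_{\delta\to0}\Sigma_\delta(E)\leq5\Pa(E).
\end{equation}
This completes the proof. \qed

\begin{rem}[an explicit sum]\label{r:explicit}
The construction of \S\ref{s:mass} makes sense for every compact $E$, and the proof of the first inequality in \eqref{e:final} needs only that the lower limit be finite. Hence
\[
\Ho(E)\simeq\liminf_{\delta\to0}\Sigma_\delta(E)\simeq\sup_\delta\Sigma_\delta(E),
\]
however the choices in the construction are made. No optimization over packings or covers is required.
\end{rem}

\begin{rem}[metric spaces]\label{r:metric}
Every compact metric space $E$ embeds isometrically in a Banach space. A $(1/s)$-H\"older map from a compact subset of $\R$ onto $E$ extends affinely across the gaps of its domain, and its H\"older constant at most triples. Conversely, a curve through $E$ can be restricted to the preimage of $E$. Thus $E$ is a $(1/s)$-H\"older image of a compact subset of $\R$ if and only if $\Pa(E)<\infty$. Balka and Keleti \cite[\S3]{BK} show that $\delta^s(E)$ is the least $L$ such that a compact subset of $[0,L]$ maps onto $E$ with $(1/s)$-H\"older constant $1$. So $\delta^s(E)\simeq\Pa(E)$.
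\end{rem}

\part{Applications and Examples}

\section{H\"older parameterization of continua}\label{s:continua}

\subsection{Proof of Theorem \ref{t:waz}}
Suppose that $f:[0,L]\to\Gamma$ is onto and $d(f(t),f(t'))^s\leq|t-t'|$. Let $\mu$ be the image of Lebesgue measure. If $x=f(t)$ and $r\leq\diam\Gamma$, then $r^s\leq L$. The interval $[t-r^s,t+r^s]\cap[0,L]$ has length at least $r^s$ and is mapped into $K(x,r)$. Thus (1) implies (2), with $\mu(\Gamma)=L$. Clearly (2) implies (3), with $\Pi_s(\Gamma)\leq\mu(\Gamma)$.

Now assume (3), embed $\Gamma$ isometrically in a Banach space, and fix a small dyadic $\delta$. We will use the following analogue of Lemma \ref{l:basic}(1): if $r'\leq r$ and $K(x',r')$ meets $K(x,r)$, then $x'\in K(x,3r)$.

\emph{Step 1: the measure.} Treat the radii $r\in\D(\Gamma)$ with $r\geq\delta$ in increasing order. Let $\mu_{<r}$ be the mass placed at earlier radii. Select a maximal disjoint family of sets $K(x,r)$ with $\mu_{<r}(K(x,3r))<r^s$, and place mass $r^s$ at each of their centers. The family is finite by (3). By maximality, the final measure $\mu$ satisfies
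\begin{equation}\label{e:lower}
\mu(K(x,3r))\geq r^s\qquad\text{for all $x\in\Gamma$ and all $r\in\D(\Gamma)$ with $r\geq\delta$}.
\end{equation}

Go through the selected sets in order of decreasing radius, and keep each one that is disjoint from those already kept. A set that is not kept meets a kept set $K(x,r)$ of strictly larger radius, so its mass is counted in $\mu_{<r}(K(x,3r))<r^s$. Hence $\mu(\Gamma)\leq2\Pi_s(\Gamma)$.

\emph{Step 2: the curve.} Let $V$ be a maximal subset of $\Gamma$ whose points have mutual distances greater than $\delta$. The sets $K(v,\delta/2)$ are disjoint, so $\delta^s\card V\lesssim\Pi_s(\Gamma)$. Also $(\diam\Gamma)^s\leq\Pi_s(\Gamma)$. Let $p:\Gamma\to V$ move each point by at most $\delta$, and let $\mu'$ be $8^s$ times the image of $\mu$ under $p$. Fix $v_0\in V$, and put $Z_\e=\{v_0\}$ for $\e\geq4\delta$ and $Z_\e=V$ for $\e<4\delta$.

Let $x\in V$, $\e\geq4\delta$, and $r\geq16\e$. Any two points of a connected set are joined by a $\delta$-chain in that set, and $p$ maps $\delta$-chains to $\e$-chains. So if $r\geq\diam\Gamma$, then $I_V(x,\e,r)=V$ contains $v_0$. Otherwise, choose a dyadic $r'\in(r/8,r/4]$. Then $p$ maps $K(x,3r')$ into $I_V(x,\e,r)$, and \eqref{e:lower} gives $\mu'(I_V(x,\e,r))\geq r^s$.

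Thus Proposition \ref{p:tree} applies, with $W\lesssim\Pi_s(\Gamma)$ and $\eta=4\delta$. All edges of the resulting tree are shorter than $4\delta$. Proposition \ref{p:tour} gives a map $f_\delta$ on $[0,1]$ with
\[
|f_\delta(t)-f_\delta(t')|^s\lesssim\Pi_s(\Gamma)|t-t'|,
\]
whose image is within Hausdorff distance $4\delta$ of $\Gamma$. As in the proof of Theorem \ref{t:main}, a subsequence converges uniformly as $\delta\to0$. The limit maps $[0,1]$ onto $\Gamma$ and obeys the same bound. \qed

\subsection{Proof of Corollary \ref{c:all}}
In each case we find a finite measure with $\mu(K(x,r))\geq c_0r^s$ for some $c_0>0$ and apply Theorem \ref{t:waz}. The relevant exponents satisfy $s\geq1$, because a continuum has positive $\mathcal H^1$ measure.

(1) Bounded turning with constant $L$ gives $B(x,r/L)\subset K(x,r)$. Take $\mu=\mathcal H^s$.

(2) Put $L_i=\operatorname{Lip}\phi_i$. The set $\Gamma\setminus\bigcup_{L_i>0}\phi_i(\Gamma)$ is finite and open in $\Gamma$, hence empty. So we may discard the constant maps and assume that $L_*=\min_iL_i>0$. For a word $\omega=i_1\cdots i_k$, put $\Gamma_\omega=\phi_{i_1}\circ\dots\circ\phi_{i_k}(\Gamma)$ and $L_\omega=L_{i_1}\cdots L_{i_k}$. Let $\mu$ be the image under the coding map of the Bernoulli measure with weights $L_i^s$. Then $\mu(\Gamma_\omega)\geq L_\omega^s$.

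Given $x\in\Gamma$ and $r\leq\diam\Gamma$, let $\omega$ be the shortest initial word of a code of $x$ with $L_\omega\diam\Gamma\leq r$. The set $\Gamma_\omega$ is connected, contains $x$, and has diameter at most $r$. Thus
\[
\mu(K(x,r))\geq L_\omega^s\geq(L_*r/\diam\Gamma)^s.
\]

(3) Cutting $[0,1]$ into equal intervals shows that a $(1/s)$-H\"older image has $S_\Gamma(\e)=O(\e^{-s})$. This gives one inequality. Conversely, suppose that $s$ exceeds the right side, so that $\sum_{\e\in\D(\Gamma)}\e^sS_\Gamma(\e)<\infty$. For each $\e\in\D(\Gamma)$, cover $\Gamma$ by $S_\Gamma(\e)$ connected sets of diameter at most $\e$, and place mass $\e^s$ at one point of each. The resulting finite measure has $\mu(K(x,r))\geq(r/2)^s$. \qed

\section{Examples}\label{s:example}

We use both halves of Theorem \ref{t:main} to find the exact threshold for a family of planar sets. Let $s>1$ and $s'=s/(s-1)$. Let $\ell_0=1,\ell_1,\dots$ be dyadic numbers with $\ell_{n+1}\leq\ell_n/4$. Starting from $[0,1]$, replace each interval of generation $n$ by the two intervals of length $\ell_{n+1}$ at its ends. Let $A$ be the resulting Cantor set, and put
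\[
E=A\times[0,1],\qquad a_n=2^n\ell_n^{s-1}.
\]

\begin{prop}\label{p:example}
$\Ho(E)\simeq\big(\sum_{n\geq0}a_n^{s'}\big)^{1/s'}$.
\end{prop}

\begin{proof}
We may use the maximum norm on $\R^2$. A \emph{column} of generation $n$ is a set $(A\cap J)\times[0,1]$, where $J$ is an interval of generation $n$.

\emph{Lower bound.} Fix $N$ and let $S=(\sum_{n\leq N}a_n^{s'})^{1/s'}$. For $n\leq N$, put
\[
\e_n=\ell_n/2,\qquad r_n=\e_n(S/a_n)^{1/(s-1)}.
\]
The $2^{n+1}$ columns of generation $n+1$ are at mutual distances at least $\e_n$, so an island of level $\e_n$ stays in one of them. In each column, take islands of level $\e_n$ and radius $r_n$ centered at the heights $0,3r_n,6r_n,\dots$ in $[0,1]$. They are disjoint, and there are at least $1/(3r_n)$ of them in each column. Condition (P2) holds because $\sum_n(\e_n/r_n)^s=\sum_n(a_n/S)^{s'}=1$. Hence
\[
\Pa(E)\geq\sum_{n\leq N}\frac{2^{n+1}\e_n^s}{3r_n}\simeq S^{-1/(s-1)}\sum_{n\leq N}a_n^{s'}=S.
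\]

\emph{Upper bound.} Suppose that $S=(\sum_na_n^{s'})^{1/s'}$ is finite, and note that $S\geq a_0=1$. Let $\mu$ be $2S$ times the product of the natural probability measure on $A$ and Lebesgue measure. Put $t_n=\min\{1,(2^{-n}S)^{1/(s-1)}\}$. For dyadic $\e\in(\ell_{n+1},\ell_n]$, let $Z_\e$ contain one point at each of the heights $0,t_n,2t_n,\dots$ in each column of generation $n+1$.

For such $\e$ and for $r\geq\e$, the island $I(x,\e,r)$ contains all points of the column of $x$ of generation $n+1$ whose height is within $r$ of the height of $x$. If $r\leq t_n$, its measure is at least $2^{-n}Sr\geq r^s$. If $r>t_n$, it meets $Z_\e$. So we have a cover, and
\[
\Co(E)\lesssim S+\sum_n\frac{2^n\ell_n^s}{t_n}\leq S+\sum_n2^n\ell_n^s+S^{-1/(s-1)}\sum_na_n^{s'}\lesssim S.\qedhere
\]
\end{proof}

For comparison, there are $2^n/\ell_n$ dyadic squares $Q$ of side $\ell_n$ whose four corners lie in $E$. Each has $\beta_E(3Q)>1/9$, which exceeds the constant $\beta_0$ of \cite{BNV}. So \eqref{e:BNV} requires $\sum_na_n<\infty$, and so does the covering number condition of \cite{BV1,BZ}.

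For instance, let $1<s\leq3/2$ and $\theta\geq0$, and take
\[
\ell_n=2^{-\lceil(n+\theta\log_2(n+1))/(s-1)\rceil},\qquad\text{so that}\quad a_n\simeq(n+1)^{-\theta}.
\]
The earlier sufficient conditions apply only when $\theta>1$. By Proposition \ref{p:example}, $E$ lies on a $(1/s)$-H\"older curve if and only if $\theta>1-1/s$.

\appendix

\section{Partitions into connected heavy families}\label{a:partition}

A \emph{$t$-component} of a subset of a metric space is a maximal set in which any two points can be joined by steps of length at most $t$ within the subset. The next lemma follows Papasoglu \cite{Pap}.

\begin{lem}\label{l:decomp}
Let $(Y,\sigma)$ be a finite metric space, with infinite distances allowed. Let $q,m$ be positive integers, let $t>0$, and put $R=qmt$. If every closed ball of radius $R$ has fewer than $m^q$ points, then $Y$ can be partitioned into sets $Y_1,\dots,Y_q$ whose $t$-components all have diameter at most $2R$.
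\end{lem}

\begin{proof}
Put $U_0=Y$. Given $U_i$, let $Y_{i+1}$ have the largest cardinality among subsets of $U_i$ whose $t$-components have diameter at most $2R$, and put $U_{i+1}=U_i\setminus Y_{i+1}$. Let $R_i=(q-i)mt$. We show by induction that every ball of radius $R_i$ in $Y$ contains fewer than $m^{q-i}$ points of $U_i$. For $i=q$, this says that $U_q$ is empty.

Assume the claim for some $i<q$ and fix $x\in Y$. One of the $m$ shells
\[
S=\{y:\rho<\sigma(x,y)\leq\rho+t\},\qquad\rho=R_{i+1},\,R_{i+1}+t,\,\dots,\,R_i-t,
\]
contains fewer than $m^{q-i-1}$ points of $U_i$. Let $B$ be the closed ball of radius $\rho$ about $x$ that this shell surrounds. Every $t$-component of $(Y_{i+1}\cup(U_i\cap B))\setminus S$ lies in $B$ or in a $t$-component of $Y_{i+1}$. By the choice of $Y_{i+1}$, it follows that $\card(U_{i+1}\cap B)\leq\card(U_i\cap S)<m^{q-i-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:partition}]
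Choose an integer $q>2s$ and a dyadic $m\geq96q^2$. Put $\lambda=m^2$, $t=8r$, and $R=qmt$. Select a maximal collection of disjoint connected heavy families of diameter at most $2R$, and call them \emph{cores}. Let $Y$ be the set of cells that are in no core. For distinct $Q,Q'\in Y$, let $\sigma(Q,Q')$ be the least diameter of a path of cells in $Y$ from $Q$ to $Q'$, or $\infty$ if there is none. This defines a metric on $Y$.

A $\sigma$-ball of radius $R$ is a connected family of diameter at most $2R$. By maximality it is not heavy, so it has fewer than $\lambda^s<m^q$ members. Let $Y_1,\dots,Y_q$ be given by Lemma \ref{l:decomp}.

For $Q\in Y$, the family provided by hypothesis (3) must meet a core. Hence there is a path $P(Q)$ in $Y$, of diameter at most $4r$, from $Q$ to a cell adjacent to a core. For each $t$-component $C$ of $Y_i$, put $P(C)=\bigcup_{Q\in C}P(Q)$. This family has diameter at most $2R+8r$. For fixed $i$ the families $P(C)$ are pairwise disjoint, because a common cell of $P(Q)$ and $P(Q')$ forces $\sigma(Q,Q')\leq8r=t$.

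We now assign every cell to a core. Initially, only the cells of the cores are assigned. At stage $i=1,\dots,q$, treat each $t$-component $C$ of $Y_i$ as follows. If $P(C)$ has an unassigned cell, then by following one of the paths $P(Q)$ we find an unassigned cell of $P(C)$ with an assigned neighbor that lies in $P(C)$ or in a core. Assign this cell to the same core as that neighbor, and repeat until all of $P(C)$ is assigned.

The family assigned to a core remains connected and heavy throughout. A cell assigned at stage $i$ is joined, within one family $P(C)$, to a neighbor of a cell that was assigned to the same core before stage $i$. By hypothesis (2), its points are within $2R+12r\leq5R$ of that earlier cell. After $q$ stages all cells are assigned, and every point is within $5qR$ of its core. Each of the final families therefore has diameter at most $(10q+2)R\leq96q^2mr\leq\lambda r$.
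\end{proof}

\section{Coloring a sequence at all thresholds}\label{a:color}

Lemma \ref{l:color} is the case of six colors in \cite[Corollary 4.1]{Asi}. We recall the argument.

\begin{proof}[Proof of Lemma \ref{l:color}]
Reveal the indices in order of decreasing $g_i$, and keep the revealed indices in their natural order. We maintain a partial coloring, in which colors are never changed, with two properties.
\begin{enumerate}
\item[(a)] Two indices of the same color have at least five revealed indices between them.
\item[(b)] For each color, every run of consecutive revealed indices that avoids this color has length at most $15$.
\end{enumerate}
Revealing a new, uncolored index preserves (a). If (b) now fails for some color $j$, then it fails for a single run, of length exactly $16$. By (a), the middle six indices of this run contain each of the other five colors at most once, so one of them is uncolored. Give it color $j$. This restores (b) for $j$ and preserves (a). Do the same for each color in turn.

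At the end, color the remaining indices arbitrarily. Each set $\{i:g_i\geq u\}$ is the revealed set at some stage, so (b) gives the conclusion.
\end{proof}

\begin{thebibliography}{BMNS}

\bibitem[A+]{Asi} A.~Asinowski, J.~Cardinal, N.~Cohen, S.~Collette, T.~Hackl, M.~Hoffmann, K.~Knauer, S.~Langerman, M.~Laso\'n, P.~Micek, G.~Rote, and T.~Ueckerdt, \emph{Coloring hypergraphs induced by dynamic point sets and bottomless rectangles}, arXiv:1302.2426.

\bibitem[BM]{BM} M.~Badger and S.~McCurdy, \emph{Subsets of rectifiable curves in Banach spaces I: sharp exponents in traveling salesman theorems}, arXiv:2002.11878.

\bibitem[BNV]{BNV} M.~Badger, L.~Naples, and V.~Vellis, \emph{H\"older curves and parameterizations in the Analyst's Traveling Salesman theorem}, Adv. Math. \textbf{349} (2019), arXiv:1806.01197.

\bibitem[BV1]{BV1} M.~Badger and V.~Vellis, \emph{Geometry of measures in real dimensions via H\"older parameterizations}, arXiv:1706.07846.

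\bibitem[BV2]{BV2} M.~Badger and V.~Vellis, \emph{H\"older parameterization of iterated function systems and a self-affine phenomenon}, arXiv:1910.08850.

\bibitem[BK]{BK} R.~Balka and T.~Keleti, \emph{Lipschitz images and dimensions}, Adv. Math. \textbf{446} (2024), 109669.

\bibitem[BZ]{BZ} Z.~M. Balogh and R.~Z\"ust, \emph{Box-counting by H\"older's traveling salesman}, arXiv:1907.05227.

\bibitem[BMNS]{BMNS} T.~Banakh, T.~Martyniuk, M.~Nowak, and F.~Strobin, \emph{A controlled Hahn--Mazurkiewicz theorem and its applications}, arXiv:2305.17200.

\bibitem[BT]{BT} T.~Banakh and M.~Tuncali, \emph{Controlled Hahn--Mazurkiewicz theorem and some new dimension functions of Peano continua}, Topology Appl. \textbf{154} (2007).

\bibitem[D+]{DEL} L.~Drexler, J.~Eube, K.~Luo, D.~Reineccius, H.~R\"oglin, M.~Schmidt, and J.~Wargalla, \emph{Connected $k$-center and $k$-diameter clustering}, arXiv:2211.02176.

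\bibitem[GW]{GW} M.~X. Goemans and D.~P. Williamson, \emph{A general approximation technique for constrained forest problems}, SIAM J. Comput. \textbf{24} (1995).

\bibitem[J]{Jones} P.~W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. \textbf{102} (1990).

\bibitem[MM]{MM} M.~A. Mart\'in and P.~Mattila, \emph{On the parametrization of self-similar and other fractal sets}, Proc. Amer. Math. Soc. \textbf{128} (2000).

\bibitem[O]{Ok} K.~Okikiolu, \emph{Characterization of subsets of rectifiable curves in $\R^n$}, J. London Math. Soc. \textbf{46} (1992).

\bibitem[P]{Pap} P.~Papasoglu, \emph{Polynomial growth and asymptotic dimension}, arXiv:2107.01972.

\bibitem[R]{Remes} M.~Remes, \emph{H\"older parametrizations of self-similar sets}, Ann. Acad. Sci. Fenn. Math. Diss. \textbf{112} (1998).

\bibitem[S]{Schul} R.~Schul, \emph{Subsets of rectifiable curves in Hilbert space---the analyst's TSP}, J. Anal. Math. \textbf{103} (2007).

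\end{thebibliography}

\end{document}
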